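\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\oH}{\bar{\mathcal{H}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
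\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Gradings and cellular bases of Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be the Hecke algebra of a finite complex reflection group $W$ over
$\C$, at arbitrary non-zero values of the parameters. We show that $H$ has a
non-negative $\Z$-grading with semisimple part of degree zero. If the braid
generators act semisimply, then $H$ is isomorphic to the graded algebra of its
radical filtration. If $W$ is a Coxeter group, then Geck's cellular structure
can be made homogeneous, so that $H$ is a graded cellular algebra. The graded
decomposition numbers have the positivity and parity properties known in
type $A$, and they refine Jantzen's sum formula. Gradings were previously
available for the groups $G(r,p,n)$, through quiver Hecke algebras. Our
argument is uniform and rests on the Galois action on the profinite braid group.
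\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be the Iwahori--Hecke algebra of a finite Coxeter group $W$ over a
field, with the parameters specialised so that $H$ need not be semisimple.
Geck \cite{Ge1}, \cite{Ge2} proved that $H$ is cellular in the sense of
Graham and Lehrer \cite{GL}, provided that the bad primes are invertible. Thus
Specht modules and unitriangular decomposition matrices exist in all types.

For the symmetric groups, and more generally for the groups $G(r,1,n)$, this
theory has since been refined by a grading. Brundan--Kleshchev \cite{BK1} and
Rouquier \cite{Ro} identified the Hecke algebra with a cyclotomic quiver Hecke
algebra, and Hu and Mathas \cite{HM} constructed a homogeneous cellular basis.
In characteristic zero the graded decomposition numbers are the coefficients
of a canonical basis \cite{BK2}, so those off the diagonal lie in $t\N[t]$.
The grading was carried over to $G(r,p,n)$ by Rostam \cite{Ros} and
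Hu--Mathas--Rostam \cite{HMR}. All these constructions depend on
Jucys--Murphy elements, and so they do not apply to the exceptional groups.
To our knowledge, the existence of such a grading in general has been open.

The purpose of this paper is to construct the grading in characteristic zero
for all types at once. We obtain the following results.
\begin{itemize}
\item For every finite complex reflection group and all non-zero complex
parameters, the Hecke algebra is non-negatively graded, with semisimple part of
degree zero. If the eigenvalues of each braid generator are distinct, it is
generated in degrees $0$ and $1$ (Corollary~\ref{allpar}).
\item For every finite Coxeter group, it is a graded cellular algebra. The
graded decomposition numbers off the diagonal lie in $t\N[t]$, each of them is
even or odd, and their derivatives at $t=1$ are the Jantzen coefficients
(Theorem~\ref{main}). Gradedness and cellularity persist in all but finitely
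many characteristics (Corollary~\ref{largep}).
\item For every finite Coxeter group, if no parameter $q_s$ equals $-1$, then
the Ext-quiver is bipartite and the projective indecomposable modules are
rigid (Corollary~\ref{loewy}).
\item For every Weyl group, the isomorphism type of the Hecke algebra over $\C$
or over any finite field depends only on the multiplicative relations among
the parameters (Theorem~\ref{indep}). For $G(r,1,n)$, independence of this
kind goes back to \cite{BK1}.
\end{itemize}

The source of the grading is arithmetic. The braid group is the fundamental
group of a variety over a number field, so a Galois group acts on its profinite
completion. This action raises each braid generator to a power, up to
conjugacy, and therefore it respects the shape of the Hecke relations. The
eigenvalues of a Frobenius element then grade the Hecke algebra. Positivity
comes from the theorems of Deligne \cite{De} and L.~Lafforgue \cite{La} on
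weights, and parity from a theorem of Petrov \cite{Pe}.

The idea of grading an algebra by Frobenius weights is taken from
Beilinson--Ginzburg--Soergel \cite{BGS}. Lafforgue's theorem was used to put
weights on completed fundamental groups by Pridham \cite{Pr}. Actions of the
Grothendieck--Teichm\"uller group on Hecke algebra representations of the
classical braid groups were studied by Marin \cite{Ma}.

The sections are arranged as follows. In Section~2 we set up the Galois action
and reduce to parameters which are roots of unity. In Section~3 we grade a
formal deformation of the Hecke algebra. In Section~4 we specialise to Coxeter
groups and show that the grading is symmetric, essentially unique, and subject
to a parity condition. The graded cellular basis is constructed in Section~5.

We end this introduction by fixing notation. Let $V$ be a finite-dimensional
complex vector space and $1\neq W\subseteq\mathrm{GL}(V)$ a finite group
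generated by complex reflections. Let $V^{\mathrm{reg}}$ be the complement of
the reflecting hyperplanes, and put
\[X=V^{\mathrm{reg}}/W,\qquad B=\pi_1(X,x).\]
The quotient $V/W$ is an affine space. The irreducible components $\Delta_c$
of $(V/W)\setminus X$ are indexed by the $W$-orbits $c$ of reflecting
hyperplanes. Let $e_c$ be the order of the pointwise stabiliser of a hyperplane
in $c$. Let $\sigma_c\in B$ be a meridian, that is, a small positive loop around
a general point of $\Delta_c$. It is well defined up to conjugacy, and the
conjugates of the $\sigma_c$ generate $B$.

A \emph{parameter} in a commutative ring $R$ is a tuple $u=(u_{c,j})$ of units,
where $1\leq j\leq e_c$. Products and powers of such tuples are taken
componentwise. Following Brou\'e--Malle--Rouquier \cite{BMR}, we set
\[H_R(u)=R[B]\Big/\Bigl(\prod_{j}(\sigma_c-u_{c,j})\;\Big|\;\text{all }c\Bigr),\]
and we write $T_b$ for the image of $b\in B$. This algebra is free of rank $|W|$
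over $R$. That was conjectured in \cite{BMR}; see \cite{Ts} for the last cases
and for references to the others. A parameter in a field is called
\emph{regular} if $u_{c,j}\neq u_{c,j'}$ for all $c$ and all $j\neq j'$.

\begin{exmp}\label{cox}
Let $(W,S)$ be a finite Coxeter system. Then $B$ is the Artin group of $W$,
and its standard generators are meridians. For the parameter
$(v_s,-v_s^{-1})$ we obtain the Iwahori--Hecke algebra, with basis
$\{T_w\mid w\in W\}$ and relations $(T_s-v_s)(T_s+v_s^{-1})=0$. This parameter
is regular if and only if $q_s:=v_s^2\neq-1$ for all $s\in S$. Rescaling the
generators replaces it by $(q_s,-1)$.
\end{exmp}

\section{The Galois action on the braid group}

Let $K\subseteq\C$ be a number field over which the representation $V$ of $W$
is defined. Then $X$ and all $\Delta_c$ are defined over $K$, and we take the
base point $x$ in $X(K)$. The profinite completion $\hat B$ of $B$ is the
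\'etale fundamental group of $X_{\bar K}$. Hence
$G_K=\mathrm{Gal}(\bar K/K)$ acts continuously on $\hat B$. Let
$\chi\colon G_K\to\hat\Z^\times$ be the cyclotomic character. The element
$\sigma_c$ generates an inertia group along $\Delta_c$, and the Galois group
acts on inertia through $\chi$ (see \cite[\S 7.3]{Se}). Thus
\begin{equation}\label{inertia}
g(\sigma_c)\text{ is conjugate in $\hat B$ to }\sigma_c^{\chi(g)}
\qquad\text{for all }g\in G_K.
\end{equation}

If $R$ is a profinite commutative ring, then $H_R(u)$ is a profinite ring as
well. So $T_b$ is defined for all $b\in\hat B$, and $u^r$ is defined for all
$r\in\hat\Z$.

\begin{lem}\label{twist}
Let $u$ be a parameter in a profinite commutative ring $R$ and let $g\in G_K$.
Then there is an isomorphism of $R$-algebras
\[\theta_g\colon H_R(u^{\chi(g)})\longrightarrow H_R(u),\qquad
T_b\longmapsto T_{g(b)}\quad(b\in\hat B).\]
\end{lem}

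\begin{proof}
Let $T=T_{\sigma_c}\in H_R(u)$. If $r$ is a positive integer, then
$T^r-u_{c,j}^r$ is a multiple of $T-u_{c,j}$ in $R[T]$. Hence
$\prod_j(T^r-u_{c,j}^r)=0$. By continuity this holds for all $r\in\hat\Z$.
So, by \eqref{inertia}, the homomorphism $B\to H_R(u)^\times$,
$b\mapsto T_{g(b)}$, satisfies the defining relations of $H_R(u^{\chi(g)})$.
This gives $\theta_g$, and the stated formula extends from $B$ to $\hat B$ by
continuity. Since $g(\hat B)=\hat B$, the map $\theta_g$ is surjective. Both
algebras are free of rank $|W|$, so it is bijective.
\end{proof}

The complex parameters form an algebraic torus. For a complex parameter $u$,
let $G(u)$ be the Zariski closure of the cyclic group generated by $u$. This is
the subgroup defined by the multiplicative relations among the $u_{c,j}$. Let
$Z(u)$ be the connected component of $G(u)$ which contains $u$.

\begin{prop}\label{torsion}
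We have $H_\C(u')\cong H_\C(u)$ for all $u'$ in a dense open subset of $Z(u)$.
In particular, $H_\C(u)\cong H_\C(\zeta)$ for some $\zeta\in Z(u)$ whose
entries are roots of unity. If $u$ is regular, then $\zeta$ can be chosen
regular.
\end{prop}

\begin{proof}
By Cassels' theorem \cite{Ca}, there are a prime $\ell$ and an embedding
$\Q(u)\subseteq\Q_\ell$ under which all $u_{c,j}$ are units of $\Z_\ell$. We
embed $\Q_\ell$ into $\C$ over $\Q(u)$. For $r\in\hat\Z$, the power $u^r$
depends only on the image of $r$ in
$\Omega=\varprojlim_n\Z/(\ell-1)\ell^n\Z$. Lemma~\ref{twist}, with
$R=\Z_\ell$, shows that
\begin{equation}\label{powers}
H_\C(u^r)\cong H_\C(u)\quad\text{if $r\in\Z$ has the same image in $\Omega$ as
some $\chi(g)$.}
\end{equation}
Now $\chi(G_K)$ is open in $\hat\Z^\times$. So there is an integer $M>0$ such
that \eqref{powers} applies to all $r\equiv1\bmod M$. We may assume that $M$ is
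divisible by the number of components of $G(u)$. Then these points $u^r$ form a
Zariski dense subset of $uG(u)^\circ=Z(u)$.

By Chevalley's theorem, the set of all $u'$ with $H_\C(u')\cong H_\C(u)$ is
constructible. Hence it contains a dense open subset of $Z(u)$. Finally, the
points of finite order are dense in $Z(u)$, and regularity is an open condition.
\end{proof}

\begin{thm}\label{indep}
Let $W$ be a Weyl group and let $k$ be $\C$ or a finite field. If two
parameters $u,u'$ in $k$ satisfy the same multiplicative relations, then
$H_k(u)\cong H_k(u')$ as $k$-algebras. In particular, the Hecke algebra with
parameter $(q,-1)$ depends only on the order of $q$ in $k^\times$.
\end{thm}

\begin{proof}
We can take $K=\Q$, so that $\chi$ is surjective. If $k$ is finite, then
$u'=u^r$ for some $r\in\hat\Z^\times$, and Lemma~\ref{twist} applies with $R=k$.

Let $k=\C$. Then $G(u)=G(u')$. The component group is cyclic, of order $n$ say,
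and each of $Z(u)$ and $Z(u')$ generates it. Let $\ell$ be as in the previous
proof. Choose an integer $r$ prime to $n\ell(\ell-1)$ such that $u^r\in Z(u')$.
By \eqref{powers} we have $H_\C(u)\cong H_\C(u^r)$. Since $G(u^r)=G(u')$, we
also have $Z(u^r)=Z(u')$. Two dense open subsets of this irreducible variety
meet, so Proposition~\ref{torsion} gives $H_\C(u^r)\cong H_\C(u')$.
\end{proof}

\section{Positive gradings}

Throughout this section, $\zeta=(\zeta_{c,j})$ is a parameter consisting of
complex roots of unity and $m=(m_{c,j})$ is a tuple of integers. We put
\[\cO=\C[[h]],\qquad \cH=H_\cO(\zeta e^{mh}),\qquad
\oH=\cH/h\cH=H_\C(\zeta).\]

\subsection{Gradings and derivations}\label{conn}
Let $\partial=2h\,d/dh$. A \emph{connection} on a free $\cO$-module $M$ of
finite rank is a $\C$-linear map $\nabla\colon M\to M$ such that
$\nabla(fy)=\partial(f)y+f\nabla(y)$ for $f\in\cO$ and $y\in M$. Its
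eigenvalues on $h^nM/h^{n+1}M$ are those on $M/hM$, increased by $2n$. So, for
fixed $a\in\C$, the generalised $a$-eigenspace of $M/h^nM$ is independent of
$n$ for large $n$. It lifts to a subspace $M_a\subseteq M$, whose elements are
called \emph{homogeneous of degree $a$}. We have $M=\prod_aM_a$ and
$hM_a\subseteq M_{a+2}$, and $M$ has a homogeneous $\cO$-basis.

\begin{defn}
An \emph{Euler derivation} of $\cH$ is a connection $\sE$ which is also a
derivation. It satisfies $\cH_a\cH_b\subseteq\cH_{a+b}$, and we call the
decomposition $\cH=\prod_a\cH_a$ a \emph{grading} of $\cH$. The grading is
\emph{positive} if all degrees which occur are non-negative real numbers and
the algebra $\cH_0$ is semisimple.
\end{defn}

Thus $h$ always has degree $2$, and a grading of $\cH$ induces one on $\oH$.
The map which acts as the scalar $a$ on $\cH_a$ is again an Euler derivation,
and it defines the same grading. We call it the \emph{degree operator} of the
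grading. For a positive grading, the Jacobson radical is
$\rad\cH=\prod_{a>0}\cH_a$.

\subsection{A curve in $X$}\label{curve}
The normal projective variety $Y=\mathbb{P}(V\oplus\C)/W$ contains $X$ as an
open subset. The boundary consists of the closures of the $\Delta_c$ and the
image of $\mathbb{P}(V)$. Let $z$ be the number of scalars in $W$. A meridian
$\beta$ around the image of $\mathbb{P}(V)$ is an orbit of the group
$S^1/\mu_z$, acting on $X$ by scalar multiplication. Hence $\beta$ is central
in $B$.

Let $\bar C\subseteq Y$ be a general complete intersection curve defined over
$\bar\Q$, and put $C=\bar C\cap X$. (If $\dim V=1$, then $\bar C=Y$.) By
Bertini's theorem, $\bar C$ is smooth and connected, and it meets the boundary
transversally at general points. So the local monodromy at each point of
$\bar C\setminus C$ is conjugate to some $\sigma_c$ or equal to $\beta$. By the
Lefschetz theorem \cite[II.5.1]{GM}, the map $\pi_1(C)\to B$ is surjective.

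We move $x$ to an algebraic point of $C$. We then enlarge $K$ so that
$\bar C$, the points of $\bar C\setminus C$, the point $x$ and all
$\zeta_{c,j}$ are defined over $K$. Let $\pi$ be the \'etale fundamental group of
$C_{\bar K}$. The surjection $\pi\to\hat B$ is $G_K$-equivariant.

\subsection{Galois representations}\label{galrep}
Choose a prime $\ell$ which is congruent to $1$ modulo the orders of all
$\zeta_{c,j}$. We identify the coefficient field $\C$ with the completion
$\C_\ell$ of $\bar\Q_\ell$, as abstract fields. Then $\zeta_{c,j}\in\Z_\ell$.
Let $R=\Z_\ell[[y]]$ and $u=\zeta(1+y)^m$.

For $g\in G_K$, consider the continuous automorphism of $R$ given by
$1+y\mapsto(1+y)^{\chi(g)}$. It takes $u$ to $u^{\chi(g)}$, because
$\zeta^{\chi(g)}=\zeta$. So it induces a ring isomorphism
$H_R(u)\to H_R(u^{\chi(g)})$. Composing with $\theta_g$, we obtain a semilinear
automorphism of $H_R(u)$ which sends $T_b$ to $T_{g(b)}$ for all $b\in\hat B$.
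This defines a continuous action of $G_K$ which preserves the ideals $(y^n)$.

Put $M_n=\Q_\ell\otimes_{\Z_\ell}H_R(u)/(y^n)$ and $h=\log(1+y)$. Then $G_K$
acts on $M_n$ by $\Q_\ell$-algebra automorphisms, and
\begin{equation}\label{tate}
\C\otimes_{\Q_\ell}M_n=\cH/h^n\cH,\qquad g(h)=\chi_\ell(g)h,\qquad
h^jM_n/h^{j+1}M_n\cong M_1(j)\quad(j<n).
\end{equation}
Here $\chi_\ell$ is the $\ell$-adic component of $\chi$ and $(j)$ denotes a
Tate twist. The image of $\pi$ spans $M_1$.

\subsection{Weights}
We shall use the following two theorems. Let $C_0$ be a smooth geometrically
connected curve over a finite field $\F$ with $N$ elements, where $\ell\nmid N$.
A Frobenius module has weight $w$ if the eigenvalues of the geometric Frobenius
element have absolute value $N^{w/2}$.
\begin{itemize}
\item[(W1)] An irreducible lisse $\bar\Q_\ell$-sheaf on $C_0\otimes\bar\F$
which is isomorphic to its Frobenius pull-back descends to a lisse sheaf on
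$C_0$ which is pure of weight $0$. (By \cite[1.3.4, 1.3.14]{De} it has a
descent whose determinant has finite order, and this is pure by
\cite[Th\'eor\`eme~VII.6]{La}.)
\item[(W2)] If $\cF$ is lisse and pure of weight $0$ on $C_0$, then the weights
of $H^1(C_0\otimes\bar\F,\cF)$ are integers $\geq1$. The subspace of classes
which vanish on the inertia groups at all boundary points is pure of weight
$1$. (See \cite[3.3.5, 3.2.3]{De}. This subspace is the first cohomology of
$j_*\cF$ on the complete curve.)
\end{itemize}

\begin{thm}\label{pos}
The algebra $\cH$ has a positive grading in which all degrees are integers. If
$\zeta$ is regular, then this grading can be chosen such that
$(\rad\oH)^k=\bigoplus_{a\geq k}\oH_a$ for all $k\geq0$.
\end{thm}

\begin{proof}
\emph{Step 1: Reduction to a finite field.} The map $\pi\to M_1^\times$ has its
image in $H_{\Z_\ell}(\zeta)^\times$, an extension of a finite group by a
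pro-$\ell$ group. Choose a prime $p\neq\ell$ which does not divide the order of
this finite group, and a place of $K$ above $p$ at which $\bar C$, together with
its boundary points and $x$, has good reduction. Let $C_0$ be the reduction of
$C$, a curve over the residue field $\F$. By Grothendieck's specialisation
theorem \cite[XIII.2]{SGA}, the groups $\pi$ and $\pi_1(C_0\otimes\bar\F)$ have
the same maximal prime-to-$p$ quotient. This identification respects the inertia
groups at the boundary and the action of the decomposition group. So every
finite-dimensional module over $A:=\bar\Q_\ell\otimes M_1$ is a lisse sheaf on
$C_0\otimes\bar\F$. Since the image of $\pi$ spans $A$, a map of such sheaves is
the same as a map of $A$-modules.

Let $\Phi\in G_K$ be an arithmetic Frobenius element at the chosen place. It
permutes the finitely many simple $A$-modules. Replacing $\Phi$ by a power and
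$\F$ by the corresponding extension, we may assume that it fixes each of them
up to isomorphism. Put $N=|\F|$. We say that an eigenvalue $\alpha$ of $\Phi$
has degree $a$ if $|\alpha|=N^{a/2}$. Thus the degree is the negative of the
weight.

\emph{Step 2: The eigenvalues on $A/\rad A$ have degree $0$.} Let $D$ be a
simple $A$-module. By (W1), it descends to a pure sheaf of weight $0$ on $C_0$.
The element $\Phi$ acts on the quotient $\End(D)$ of $A$ by conjugation with the
Frobenius automorphism of the stalk at $x$. The claim follows.

\emph{Step 3: The eigenvalues on $\rad A/(\rad A)^2$ have integral degree
$\geq1$.} Let $D,D'$ be simple $A$-modules. In an extension
$0\to D'\to U\to D\to0$, each element of $\rad A$ induces a linear map $D\to D'$.
This gives the usual isomorphism
\[\rad A/(\rad A)^2\;\cong\;\bigoplus_{D,D'}\Ext^1_A(D,D')^*\otimes\Hom(D,D'),\]
where $\Hom(D,D')$ is the space of all linear maps. It is natural, so it
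commutes with $\Phi$. The space $\Hom(D,D')$ is the stalk at $x$ of a sheaf
$\cF$ which is pure of weight $0$. An extension of $A$-modules which splits over
$\pi$ splits over $A$. So we have a $\Phi$-equivariant inclusion
\[\Ext^1_A(D,D')\subseteq H^1(C_0\otimes\bar\F,\cF).\]
By (W2), the weights of the left hand side are integers $\geq1$. These are the
degrees of $\Phi$ on its dual.

\emph{Step 4: If $\zeta$ is regular, the degrees in Step~3 are equal to $1$.}
By (W2), it is enough to show that each local monodromy element acts
semisimply on every non-split extension $U$ as above. For then the extension
splits over each inertia group. The elements $\sigma_c$ act semisimply because
$\zeta$ is regular.

The central element $\beta$ acts as an endomorphism of $U$. If $D\not\cong D'$,
then $\End_A(U)=\bar\Q_\ell$ and we are done. If $D=D'$, then $\End_A(U)$ is the
ring of dual numbers $\bar\Q_\ell[\epsilon]$, and $U$ is free of rank
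$d=\dim D$ over it. Write $b(1+b'\epsilon)$ for the action of $\beta$, with
$b,b'\in\bar\Q_\ell$. Consider determinants over $\bar\Q_\ell[\epsilon]$. The
eigenspaces of $\sigma_c$ are direct summands of $U$, hence free. So the
determinant of $\sigma_c$ lies in $\bar\Q_\ell^\times$. The conjugates of the
$\sigma_c$ generate $B$, so the same is true of the determinant
$b^d(1+db'\epsilon)$ of $\beta$. Hence $b'=0$, as required.

\emph{Step 5: The grading.} The space $(\rad A)^k/(\rad A)^{k+1}$ is a quotient
of the $k$-th tensor power of $\rad A/(\rad A)^2$. So the degrees of $\Phi$ on
it are integers $\geq k$, and they are equal to $k$ if $\zeta$ is regular. By
\eqref{tate} we have $\Phi(h)=Nh$, so $h$ has degree $2$. It follows that all
eigenvalues of $\Phi$ on $\cH/h^n\cH$ have non-negative integral degree, and
that those on the radical have positive degree.

Let $\sE$ act as the scalar $a$ on the generalised eigenspaces of degree $a$ in
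$\cH/h^n\cH$. As $\Phi$ is an algebra automorphism, $\sE$ is a derivation, and
$\sE(h)=2h$. These maps are compatible as $n$ varies. Their limit is an Euler
derivation of $\cH$ with the required properties.
\end{proof}

\begin{cor}\label{allpar}
Let $W$ be any finite complex reflection group, let $u$ be any complex
parameter, and put $H=H_\C(u)$. Then $H$ has a $\Z$-grading
$H=\bigoplus_{a\geq0}H_a$ with $H_0$ semisimple. If $u$ is regular, then
\[H\;\cong\;\bigoplus_{k\geq0}(\rad H)^k/(\rad H)^{k+1}\qquad\text{as
$\C$-algebras.}\]
\end{cor}

\begin{proof}
Combine Proposition~\ref{torsion} and Theorem~\ref{pos}.
\end{proof}

The same Galois representations give a second grading if we use a place
above $\ell$. It need not be positive, but it controls parities.

\begin{prop}\label{even}
The algebra $\cH$ has a grading in which all degrees are even integers.
\end{prop}

\begin{proof}
Let $K'$ be the completion of $K$ at a place above $\ell$. Petrov
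\cite[\S 8]{Pe} has proved that the action of $G_{K'}$ on the pro-algebraic
completion of $\pi$ is de Rham. That is, every finite-dimensional
$G_{K'}$-stable space of matrix coefficients of continuous
$\Q_\ell$-representations of $\pi$ is a de Rham representation. The dual of
$M_1$ is such a space, because the image of $\pi$ spans $M_1$. So $M_1$ is de
Rham, and in particular Hodge--Tate.

Sen \cite{Sen} attaches to each finite-dimensional $\ell$-adic representation
$M$ of $G_{K'}$ an endomorphism $\Theta$ of $\C_\ell\otimes M$. It is functorial
in $M$, it acts on tensor products as $\Theta\otimes1+1\otimes\Theta$, and it is
the identity on $\Q_\ell(1)$. Its eigenvalues are integers if $M$ is
Hodge--Tate. Apply this to the algebras $M_n$. Multiplication is equivariant, so
we obtain compatible derivations $\Theta$ of $\cH/h^n\cH$. By \eqref{tate} they
satisfy $\Theta(h)=h$ and have integral eigenvalues. The limit of the maps
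$2\Theta$ is the required Euler derivation.
\end{proof}

\section{Symmetry, parity and uniqueness}

From now on, $(W,S)$ is a finite Coxeter system. Let $L\colon W\to\Z$ be a
weight function with $L(s)>0$ for all $s\in S$. Let $\bH$ be the Iwahori--Hecke
algebra over $\C[v,v^{-1}]$ with $v_s=v^{L(s)}$. We fix a root of unity
$\xi\in\C$ and take for $\cH$ the algebra obtained from $\bH$ by the
substitution $v\mapsto\xi e^h$. This is a special case of the setting of
Section~3, and $\oH$ is the specialisation of $\bH$ at $v=\xi$. Let
$\cK=\C((h))$. We need the following known facts.
\begin{itemize}
\item[(H1)] The algebra $\cH_\cK=\cK\otimes_\cO\cH$ is split semisimple, and
$\cH$ has a symmetrising trace $\tau$; see \cite[8.1.1, 9.3.5]{GP}.
\item[(H2)] The $\cO$-module $\cH/[\cH,\cH]$ is free; see \cite[\S 8.2]{GP}.
\item[(H3)] The algebra $\bH$ is cellular, with the anti-involution
$T_w^*=T_{w^{-1}}$; see \cite[Theorem~5.5 and Corollary~5.6]{Ge2}. In
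particular, $*$ fixes each simple factor of $\oH/\rad\oH$.
\end{itemize}

\begin{lem}\label{inner}
Every $\cO$-linear derivation of $\cH$ is inner. Hence any two Euler
derivations differ by $\ad(y)$ for some $y\in\cH$.
\end{lem}

\begin{proof}
Let $\delta$ be an $\cO$-linear derivation. By (H1), we have $\delta=\ad(y')$
for some $y'\in\cH_\cK$. For $a,b\in\cH$ we obtain
\[\tau\bigl(y'[a,b]\bigr)=\tau\bigl([y',a]\,b\bigr)=\tau\bigl(\delta(a)b\bigr)\in\cO.\]
So $a\mapsto\tau(y'a)$ is an $\cO$-valued linear form on $[\cH,\cH]$. By (H2)
it extends to $\cH$, and the extension has the form $a\mapsto\tau(ya)$ with
$y\in\cH$. Then $y'-y$ is orthogonal to all commutators. Hence it is central,
and $\delta=\ad(y)$.
\end{proof}

\begin{rem}\label{shift}
Suppose that we are given a positive grading of $\cH$, with degree operator
$\sE$. Let $z_i$ be the primitive central idempotents of $\cH_0$ and $D_i$ the
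corresponding simple modules. Let $y\in\cH$, and let $y_0$ be its component of
degree $0$. Then $\sE+\ad(y)$ preserves the filtration of $\cH$ by degree, and
it acts on the subquotient $\cH_a$ as $a+\ad(y_0)$. The $\cH_0$-bimodule
$z_i\cH_az_j$ is a direct sum of copies of $D_i\otimes D_j^*$. If it is
non-zero, the eigenvalues of $a+\ad(y_0)$ on it are therefore exactly the
numbers
\[a+\alpha-\alpha',\]
where $\alpha$ is an eigenvalue of $y_0$ on $D_i$ and $\alpha'$ is an eigenvalue
of $y_0$ on $D_j$. If $\sE+\ad(y)$ also defines a positive grading, then
$\ad(y_0)$ vanishes on $\cH_0\cong\cH/\rad\cH$ in the case of a degree operator,
and so $y_0=\sum_i\alpha_iz_i$ with $\alpha_i\in\C$.
\end{rem}

\begin{thm}\label{sym}
The algebra $\cH$ has a positive grading which is preserved by $*$. It has the
following properties.
\begin{itemize}
\item[(a)] All degrees are integers. More precisely, there are
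$\varepsilon_i\in\Z/2\Z$ such that
\[z_i\cH_az_j\neq0\quad\Rightarrow\quad a\equiv\varepsilon_i+\varepsilon_j\bmod2.\]
\item[(b)] It is unique up to conjugation by a unit of $\cH$.
\item[(c)] If $\xi^{2L(s)}\neq-1$ for all $s\in S$, then
$(\rad\oH)^k=\bigoplus_{a\geq k}\oH_a$ for all $k\geq0$.
\end{itemize}
\end{thm}

\begin{proof}
Let $\sE_1$ be the degree operator of the grading in Theorem~\ref{pos}. Then
$\sE_2={*}\circ\sE_1\circ{*}$ is the degree operator of another positive
grading. By Lemma~\ref{inner} and Remark~\ref{shift}, we have
$\sE_2=\sE_1+\ad(y)$ with $y_0=\sum_i\alpha_iz_i$. The eigenvalues of $\sE_2$ on
$\rad\cH$ are the numbers $a+\alpha_i-\alpha_j$, where $a>0$ and
$z_i\cH_az_j\neq0$. So these numbers are positive.

The average $\frac12(\sE_1+\sE_2)=\sE_1+\ad(y/2)$ is an Euler derivation which
commutes with $*$. It vanishes on $\cH/\rad\cH$. Its eigenvalues on $\rad\cH$
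are the numbers $a+\frac12(\alpha_i-\alpha_j)$, and these are positive as well.
So it defines a positive grading preserved by $*$. In the situation of (c),
both $\sE_1$ and $\sE_2$ act as $k$ on $(\rad\oH)^k/(\rad\oH)^{k+1}$. Hence so
does their average, and (c) follows.

We now let $\sE$, $\cH_a$ and $z_i$ refer to this new grading. By (H3) we have
$z_i^*=z_i$. So $*$ interchanges $z_i\cH_az_j$ and $z_j\cH_az_i$.

(a) Let $\sE+\ad(y)$ be an Euler derivation as in Proposition~\ref{even}. For
each $i$, choose an eigenvalue $\alpha_i$ of $y_0$ on $D_i$. Assume that
$z_i\cH_az_j\neq0$. Then $z_j\cH_az_i\neq0$ as well, and Remark~\ref{shift} gives
\[a+\alpha_i-\alpha_j\in2\Z\qquad\text{and}\qquad a+\alpha_j-\alpha_i\in2\Z.\]
Adding these, we see that $a\in\Z$. Hence $\alpha_i-\alpha_j$ is an integer
congruent to $a$ modulo $2$. Fix a set of representatives for $\C/\Z$. It
remains to let $\varepsilon_i$ be the parity of the difference between
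$\alpha_i$ and its representative.

(b) Let $\sE'=\sE+\ad(y)$ be the degree operator of another positive grading
preserved by $*$. Then $y_0=\sum_i\alpha_iz_i$, so $y_0^*=y_0$ and $\ad(y_0)$
anticommutes with $*$. On the other hand, $\ad(y)$ commutes with $*$. Passing
to the subquotients $\cH_a$, we see that $\ad(y_0)$ commutes with $*$ too. Hence
$\ad(y_0)=0$, and we may assume that $y_0=0$.

Define a unit $g=\sum_{a\geq0}g_a$ recursively by $g_0=1$ and
$a\,g_a=\sum_{0<b\leq a}g_{a-b}\,y_b$. Then $\sE(g)=gy$. For $f\in\cH$ this gives
\[g^{-1}\,\sE(gfg^{-1})\,g=\sE(f)+[y,f]=\sE'(f).\]
So conjugation by $g$ takes the second grading to the first.
\end{proof}

\begin{exmp}\label{a1}
Let $W=\{1,s\}$, $L(s)=1$ and $\xi^2=-1$. The eigenvalues of $T_s$ are
$\xi e^{h}$ and $\xi e^{-h}$. With $y=\log(T_s/\xi)$ we have
$\cH=\cO[y]/(y^2-h^2)$, and $y$ has degree $2$. Thus $\oH=\C[y]/(y^2)$ is not
generated in degrees $0$ and $1$, and its simple module has a self-extension.
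So the hypothesis in Theorem~\ref{sym}(c) cannot be dropped.
\end{exmp}

\section{Graded cellular bases}

We keep the setting of Section~4 and give $\cH$ the grading of
Theorem~\ref{sym}, with degree operator $\sE$. We fix a cell datum
$(\Lambda,M,C,*)$ for $\bH$ as in (H3). In the equal parameter case, one may
take the datum which Geck obtains from the Kazhdan--Lusztig basis and the leading
matrix coefficients \cite[Theorem~5.5]{Ge2}.

We recall some notation from \cite{GL}. For $\lambda\in\Lambda$, let
$\cH(\trianglelefteq\lambda)$ and $\cH(\triangleleft\,\lambda)$ be the cell
ideals of $\cH$, and let $S^\lambda$ be the cell module over $\cO$. It carries a
symmetric bilinear form $\langle\;,\;\rangle$, and there is an isomorphism of
bimodules
\begin{equation}\label{layer}
\cH(\trianglelefteq\lambda)/\cH(\triangleleft\,\lambda)\;\cong\;
S^\lambda\otimes_\cO S^\lambda.
\end{equation}
Under this isomorphism $*$ interchanges the two factors, and the product is
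given by $(a\otimes b)(a'\otimes b')=\langle b,a'\rangle\,a\otimes b'$.

Put $\bar S^\lambda=S^\lambda/hS^\lambda$, and let $D^\lambda$ be its quotient by
the radical of the form. The non-zero modules $D^\mu$, where $\mu$ runs over a
subset $\Lambda^\circ\subseteq\Lambda$, are the simple $\oH$-modules. We use
$\Lambda^\circ$ to index the idempotents $z_\mu$ and the parities
$\varepsilon_\mu$ of Section~4. The $k$-th term $\bar S^\lambda(k)$ of the
\emph{Jantzen filtration} is the image in $\bar S^\lambda$ of
$\{a\in S^\lambda\mid\langle a,S^\lambda\rangle\subseteq h^k\cO\}$.

Following Hu and Mathas \cite{HM}, a cell datum of a $\Z$-graded algebra is
called \emph{graded} if there are functions $\deg\colon M(\lambda)\to\Z$ such
that each basis element $C^\lambda_{\fs,\ft}$ is homogeneous of degree
$\deg\fs+\deg\ft$. The cell modules are then graded. In our situation, the
homogeneous components $\bar S^\lambda_a$ are modules for
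$\cH_0\cong\oH/\rad\oH$. So we can define the \emph{graded decomposition numbers}
\[d_{\lambda\mu}(t)=\sum_a\,[\bar S^\lambda_a:D^\mu]\,t^a\qquad
(\lambda\in\Lambda,\ \mu\in\Lambda^\circ).\]
Their values at $t=1$ are the ordinary decomposition numbers.

\begin{thm}\label{main}
Let $W$ be any finite Coxeter group, $L$ any positive weight function and $\xi$
any complex root of unity. Then $\cH$ has a graded cell datum, with non-negative
degree functions, which has the same poset, anti-involution, cell ideals and cell
modules as the given one. In particular, $\oH$ is a graded cellular algebra.
Furthermore, the following hold for all $\lambda\in\Lambda$ and
$\mu\in\Lambda^\circ$.
\begin{itemize}
\item[(a)] We have $d_{\mu\mu}(t)=1$, and $d_{\lambda\mu}(t)\in t\N[t]$ if
$\lambda\neq\mu$.
\item[(b)] There is a function $\varepsilon\colon\Lambda\to\Z/2\Z$ such that
$d_{\lambda\mu}(-t)=(-1)^{\varepsilon(\lambda)+\varepsilon(\mu)}d_{\lambda\mu}(t)$.
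\item[(c)] We have
$\displaystyle d_{\lambda\mu}'(1)=\sum_{k\geq1}\,[\bar S^\lambda(k):D^\mu]$.
\end{itemize}
\end{thm}

\begin{proof}
\emph{Step 1: The cell ideals are homogeneous.} The derivation $\sE$ extends to
$\cH_\cK$, and a derivation annihilates every central idempotent. Each cell
ideal is a direct summand of $\cH$ as an $\cO$-module. So it is the intersection
of $\cH$ with a sum of simple factors of $\cH_\cK$, and hence it is stable
under $\sE$.

\emph{Step 2: The cell modules are graded.} Fix $\lambda$, and write
$S=S^\lambda$ and $U=\cK\otimes_\cO S$. By (H1), the form on $U$ is
non-degenerate. It identifies $U\otimes_\cK U$ with the simple factor
$\End_\cK(U)$ of $\cH_\cK$, where $a\otimes b$ acts as
$a'\mapsto\langle b,a'\rangle a$. The anti-involution $*$ becomes the adjoint
map.

Choose any $\C$-linear map $\nabla\colon U\to U$ with
$\nabla(fa)=\partial(f)a+f\nabla(a)$ for $f\in\cK$. Then $\sE-[\nabla,\cdot\,]$
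is a $\cK$-linear derivation of $\End_\cK(U)$, so it is inner. Adding a suitable
endomorphism to $\nabla$, we may assume that $\sE=[\nabla,\cdot\,]$. Now consider
\[\psi(a,b)=\partial\langle a,b\rangle-\langle\nabla a,b\rangle-\langle a,\nabla b\rangle.\]
This is $\cK$-bilinear. Since $\sE$ commutes with $*$, we have
$\psi(\varphi a,b)=\psi(a,\varphi^*b)$ for all $\varphi\in\End_\cK(U)$. Hence
$\psi=f\langle\;,\;\rangle$ for some $f\in\cK$. Replacing $\nabla$ by
$\nabla+f/2$, we achieve that $\psi=0$. It follows that
\begin{equation}\label{leibniz}
\sE(a\otimes b)=\nabla a\otimes b+a\otimes\nabla b\qquad\text{for all }a,b\in U.
\end{equation}

By Step~1 and \eqref{layer}, the lattice $S\otimes S$ is stable under $\sE$. Let
$(n_{ij})$ be the matrix of $\nabla$ on an $\cO$-basis $(a_j)$ of $S$. Applying
\eqref{leibniz} to $a_j\otimes a_j$, we see that $n_{ij}\in\cO$ for $i\neq j$ and
$2n_{jj}\in\cO$. So $\nabla$ is a connection on $S$. By \S\ref{conn}, it makes $S$
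into a graded $\cH$-module. The form is homogeneous of degree $0$, because
$\psi=0$.

\emph{Step 3: The degrees.} The idempotents $z_\mu$ commute with $\nabla$. So $S$
has a homogeneous basis $\{a_\fs\mid\fs\in M(\lambda)\}$ such that each $a_\fs$
lies in some $z_\mu S$. Let $\deg\fs$ be the degree of $a_\fs$.

Assume that $a_\fs\in z_\mu S$ and $a_\ft\in z_\nu S$. By \eqref{leibniz}, the
element $a_\fs\otimes a_\ft$ is the image of an element of $z_\mu\cH z_\nu$ which
is homogeneous of degree $\deg\fs+\deg\ft$. By Theorem~\ref{sym}(a), this number
is a non-negative integer, and
\begin{equation}\label{par}
\deg\fs+\deg\ft\equiv\varepsilon_\mu+\varepsilon_\nu\bmod2.
\end{equation}
Taking $\ft=\fs$, we find that $\deg\fs$ is a non-negative integer.

\emph{Step 4: The basis.} Choose elements
$b_{\fs,\ft}\in\cH(\trianglelefteq\lambda)$ of degree $\deg\fs+\deg\ft$ which map
to $a_\fs\otimes a_\ft$, and set
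\[\tilde C^\lambda_{\fs,\ft}=\tfrac12\bigl(b_{\fs,\ft}+b_{\ft,\fs}^*\bigr).\]
This element is homogeneous of the same degree and has the same image. It
satisfies $(\tilde C^\lambda_{\fs,\ft})^*=\tilde C^\lambda_{\ft,\fs}$. By induction
along the partial order, the new elements form a basis of $\cH$ and span the same
cell ideals as the old ones. The multiplication axiom of a cell datum holds
because \eqref{layer} is an isomorphism of bimodules. So we have a graded cell
datum for $\cH$ and, by reduction modulo $h$, for $\oH$.

\emph{Step 5: The decomposition numbers.} The value
$\langle a_\fs,a_\ft\rangle\in\cO$ is homogeneous of degree $\deg\fs+\deg\ft$. So
it vanishes modulo $h$ unless $\deg\fs=\deg\ft=0$. The elements
$\tilde C^\lambda_{\fs,\ft}$ with $\deg\fs=\deg\ft=0$ form a cellular basis of the
semisimple algebra $\oH_0$. By \cite[Theorem~3.8]{GL}, the form on
$\bar S^\lambda_0$ is therefore non-degenerate. Hence
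$\bar S^\lambda_0\cong D^\lambda$, which is $0$ if $\lambda\notin\Lambda^\circ$.
Since $D^\mu$ occurs exactly once in $\bar S^\mu$, we obtain (a).

By \eqref{par}, the parity of $\deg\fs+\varepsilon_\mu$, for
$a_\fs\in z_\mu S^\lambda$, depends only on $\lambda$. Call it
$\varepsilon(\lambda)$. For $\lambda=\mu\in\Lambda^\circ$ we can take $\deg\fs=0$,
so $\varepsilon(\mu)=\varepsilon_\mu$. This proves (b).

Finally, $S^\lambda$ is the orthogonal direct sum of the submodules
$z_\mu S^\lambda$ over $\cO$. By the theory of elementary divisors,
$\sum_{k\geq1}\dim z_\mu\bar S^\lambda(k)$ is the order in $h$ of the Gram
determinant of $z_\mu S^\lambda$. This determinant is non-zero and homogeneous of
degree $2\sum\deg\fs$, where the sum runs over all $\fs$ with
$a_\fs\in z_\mu S^\lambda$. So its order in $h$ is
$\sum\deg\fs=d_{\lambda\mu}'(1)\dim D^\mu$. Dividing by $\dim D^\mu$ gives (c).
\end{proof}

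By (c), if $D^\mu$ occurs exactly once in $\bar S^\lambda$, then
$d_{\lambda\mu}(t)=t^k$, where $k$ is the Jantzen layer in which it occurs. The
next result has consequences which can be stated without reference to a grading.

\begin{cor}\label{loewy}
Let $H$ be the Iwahori--Hecke algebra of a finite Coxeter group over $\C$, with
arbitrary non-zero parameters $v_s$. Then $H$ is a graded cellular algebra, with
the properties {\rm(a)} and {\rm(b)} of Theorem~\ref{main}. If $v_s^2\neq-1$ for
all $s\in S$, then the following also hold.
\begin{itemize}
\item[(a)] We have $\Ext^1_H(D^\mu,D^\nu)=0$ whenever
$\varepsilon(\mu)=\varepsilon(\nu)$. So the Ext-quiver of $H$ is bipartite, and no
simple module has a self-extension.
\item[(b)] Let $P^\mu$ be the projective cover of $D^\mu$. Then the radical series
and the socle series of $P^\mu$ coincide, and
\[\sum_{k\geq0}\,[\rad^kP^\mu/\rad^{k+1}P^\mu:D^\nu]\,t^k=
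\sum_{\lambda\in\Lambda}d_{\lambda\mu}(t)\,d_{\lambda\nu}(t).\]
\item[(c)] For $\lambda\in\Lambda^\circ$, the multiplicity of $D^\mu$ in the $k$-th
radical layer of $\bar S^\lambda$ is the coefficient of $t^k$ in
$d_{\lambda\mu}(t)$.
\end{itemize}
\end{cor}

\begin{proof}
Let $u=(v_s,-v_s^{-1})$. The relations $u_{c,1}u_{c,2}=-1$ hold on all of $Z(u)$.
So, by Proposition~\ref{torsion}, we may assume that the $v_s$ are roots of unity,
without losing the condition $v_s^2\neq-1$. Then $v_s=\xi^{L(s)}$ for suitable
$\xi$ and $L$, so $H=\oH$ and Theorem~\ref{main} applies.

Assume that $v_s^2\neq-1$ for all $s$. By Theorem~\ref{sym}(c), we have
$\rad H/(\rad H)^2\cong H_1$. By Theorem~\ref{sym}(a), we have $z_\nu H_1z_\mu=0$ if
$\varepsilon(\mu)=\varepsilon(\nu)$. This gives (a).

The algebra $H$ is generated by $H_0$ and $H_1$, and $H_0$ is semisimple. For a
graded module over such an algebra, the filtration by degree is the radical
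series if the head is simple, and it is the socle series if the socle is simple;
see \cite[Proposition~2.4.1]{BGS}. The module $P^\mu$ has simple head and simple
socle, because $H$ is symmetric. Its graded composition multiplicities are read
off from the cellular basis: by \eqref{layer}, the graded dimension of
$z_\nu Hz_\mu$ is
$\dim D^\mu\dim D^\nu\sum_\lambda d_{\lambda\mu}(t)d_{\lambda\nu}(t)$. This proves
(b). For $\lambda\in\Lambda^\circ$, the module $\bar S^\lambda$ has simple head
$\bar S^\lambda_0$, and (c) follows in the same way.
\end{proof}

\begin{cor}\label{largep}
Given $W$ and $L$, there is a finite set of primes with the following property.
Let $k$ be an algebraically closed field whose characteristic is a prime outside
this set. Then every specialisation of the Iwahori--Hecke algebra at
$v\mapsto\xi\in k^\times$ is a graded cellular algebra, with non-negative degree
functions and semisimple part of degree zero.
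\end{cor}

\begin{proof}
The zeros in $\C^\times$ of the Schur elements of $\bH$ are roots of unity; see
\cite[Chapters~8--11]{GP}. So, after excluding finitely many characteristics, the
specialised algebra is split semisimple unless $\xi$ is a zero of one of finitely
many cyclotomic polynomials. In the semisimple case we use the trivial grading.

Now fix a complex root of unity $\xi_0$, and take the poset and the degree
functions from Theorem~\ref{main}. The existence of a graded cell datum with these
data and with semisimple part of degree zero is expressed by finitely many
polynomial equations and inequations over $\Z[\xi_0]$. They have a solution in
$\C$. Hence they have one in the ring of integers of a number field with finitely
many primes inverted. Reducing this solution gives the result for all zeros of
the corresponding cyclotomic polynomial, in all but finitely many
characteristics.
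\end{proof}

\begin{rem}
Our construction does not provide explicit homogeneous generators, and it does
not give a $\Z$-grading in small positive characteristic. In both respects the
results of \cite{BK1}, \cite{HM} and \cite{Ro} are stronger for the groups
$G(r,1,n)$. We also leave open whether the Jantzen filtration of $\bar S^\lambda$
is always the filtration by degree. Theorem~\ref{main}(c) shows that this is so
when $\bar S^\lambda$ is multiplicity-free.
\end{rem}

\end{document}
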